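\documentclass{article}

\usepackage{amssymb,amsmath,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}
\newtheorem*{introqci}{Theorem \ref{thm:qci}}
\newtheorem*{introself}{Theorem \ref{thm:self}}
\newtheorem*{introex}{Theorem \ref{thm:ex}}
\newtheorem*{introkey}{Lemma \ref{lem:key}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\im}{im}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}

\begin{document}

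\title{Quasi-complete intersections and self-linked varieties\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth subvariety of dimension $n$ in complex projective $N$-space is a quasi-complete intersection if it is cut out as a scheme by one equation more than its codimension, and is self-linked if some double structure on it is a complete intersection. The criteria of Faltings and Netsvetaev for recognizing such varieties as complete intersections do not reach beyond $N=2n$, and the theorems of Beorchia--Ellia and Franco--Kleiman--Lascu on self-linkage are confined to codimension $2$. We determine the exact range in every codimension. A smooth quasi-complete intersection with $n\geq4$ is a complete intersection if $N\leq 4n-2$, a smooth self-linked variety with $n\geq3$ is a complete intersection if $N\leq 4n$, and both statements fail for every larger $N$. The examples include, in each dimension, a smooth set-theoretic complete intersection over $\CC$ which is not arithmetically Cohen--Macaulay.
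\end{abstract}

\section{Introduction}

We study the two smallest ways in which a projective variety can fall short of being a complete intersection:

\begin{question*}
Let $X\subseteq\PP^N$ be a smooth complex variety of dimension $n$ and codimension $c$. Suppose that $X$ is cut out as a scheme by $c+1$ hypersurfaces, or that it is cut out with multiplicity two by $c$ hypersurfaces. For which $n$ and $N$ must $X$ be a complete intersection?
\end{question*}

In the first case $X$ is called a \emph{quasi-complete intersection}, and in the second it is called \emph{self-linked}. The Segre threefold in $\PP^5$ is of the first kind and the cubic scroll in $\PP^4$ is of the second, so in low dimension it is customary to assume that $X$ is \emph{subcanonical}, meaning that $\omega_X\cong\OO_X(\ell)$ for some $\ell$. We answer the question with the following three results.

\begin{introqci}
Let $X\subseteq\PP^N$ be a quasi-complete intersection of pure dimension $n\geq1$. Suppose that $X$ is a smooth variety with $n\geq 4$, or more generally that $X$ is a subcanonical subscheme. If $N\leq 4n-2$, then $X$ is a complete intersection.
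\end{introqci}

\begin{introself}
Let $X\subseteq\PP^N$ have pure dimension $n\geq1$, and suppose that either
\begin{enumerate}
\item $X$ is a subcanonical self-linked subscheme, or
\item $X$ is a smooth variety, $n\geq 3$, and some primitive multiple structure on $X$ is a complete intersection.
\end{enumerate}
If $N\leq 4n$, then $X$ is a complete intersection.
\end{introself}

Primitive structures are recalled in Section 5. They include all complete intersections supported on $X$ with multiplicity at most three.

\begin{introex}
The following varieties exist, and are not arithmetically Cohen--Macaulay:
\begin{enumerate}
\item for every $n\geq 2$, a smooth subcanonical $n$-fold in $\PP^{4n-1}$ which is a quasi-complete intersection of quadrics;
\item for every $n\geq 1$, a smooth subcanonical $n$-fold in $\PP^{4n+1}$ which is self-linked by quadrics.
\end{enumerate}
\end{introex}

These varieties keep their properties when placed in a larger projective space, so the two bounds are exact. The second family also shows that a smooth complex set-theoretic complete intersection need not be a complete intersection, however large its dimension. We know of no earlier such example of dimension at least three. In that range the Lefschetz theorems exclude natural candidates such as Veronese varieties and scrolls; see B\u adescu and Valla \cite{badescu}.

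The question belongs to the circle of problems around Hartshorne's conjecture \cite{hartshorne1}, which predicts that every smooth $X$ with $n>\frac{2N}{3}$ is a complete intersection. Faltings \cite{faltings} reached this conclusion for smooth varieties cut out as schemes by $p\leq\frac N2$ equations, and Netsvetaev \cite[Theorem 3.2]{netsvetaev} allowed $p\leq n+1$ under further numerical conditions. For $p=c+1$ these inequalities read $N\leq 2n-2$ and $N\leq 2n$. Theorem \ref{thm:qci} roughly doubles this range. Theorem \ref{thm:ex} shows in addition that the fraction $\frac12$ in Faltings' criterion cannot be replaced by any number greater than $\frac34$.

Self-linked space curves were studied by Rao \cite{rao}. Beorchia and Ellia \cite[Theorem 5]{beorchia} proved that in characteristic zero a smooth subcanonical self-linked variety of codimension $2$ is a complete intersection, and Franco, Kleiman and Lascu \cite[Theorem 3.2]{franco} removed the smoothness assumption. Arsie \cite{arsie} treated subcanonical subschemes of codimension $2$ defined by at most $N-1$ equations. These results cover the case $c=2$ of Theorem \ref{thm:qci} and of part (1) of Theorem \ref{thm:self}. Their proofs split a normal bundle of rank two or use the Serre correspondence.

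Our argument works with the equations themselves. If a subcanonical $X$ is cut out by $f_1,\ldots,f_{c+1}$, then a generator of $\omega_X(-\ell)$ gives a relation $\sum f_i\sigma_i=0$ in which the $f_i$ and the $\sigma_i$ have no common zero. Unless $X$ is a complete intersection, no $\sigma_i$ is a nonzero constant. This reduces Theorem \ref{thm:qci} to a statement about polynomials.

\begin{introkey}
Let $f_1,\ldots,f_p,\sigma_1,\ldots,\sigma_p$ be forms in $N+1$ variables, none of them a nonzero constant, with $\deg f_i+\deg\sigma_i=a>0$ for all $i$. If $\sum f_i\sigma_i=0$ and the $2p$ forms have no common zero in $\PP^N$, then $4p\geq 3(N+1)$.
\end{introkey}

To prove it, we use the Jacobian matrix of the forms to map the Koszul complex of the variables into a self-dual complex whose cohomology has finite length. When $p$ is small this map can be truncated, and duality then forces the nonzero number $\prod \deg f_i\deg\sigma_i$ to vanish. The self-dual complex is given by Clifford multiplication, as in the theory of modules on quadrics of Buchweitz, Eisenbud and Herzog \cite{buchweitz}. Jacobian matrices were used to write down Koszul cycles in characteristic zero by Herzog \cite{herzog}, and three-term relations of this kind on $\PP^3$ occur in the work of Mohan Kumar, Peterson and Rao \cite{kumar} on bundles of rank two.

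Section 2 fixes conventions and collects standard facts, and Section 3 proves Lemma \ref{lem:key}. We apply it to quasi-complete intersections in Section 4 and to self-linked varieties in Section 5. The examples are constructed in Section 6.

\section{Preliminaries}

All schemes are over $\CC$, and varieties are irreducible. We write $S=\CC[x_0,\ldots,x_N]$ and $\mm=(x_0,\ldots,x_N)$. A \emph{form} of degree $d\in\ZZ$ is an element of $S_d$, so the zero polynomial may be assigned any degree. For a coherent sheaf $\mathcal F$ we put $\Gamma_*(\mathcal F)=\bigoplus_{d\in\ZZ}H^0(\mathcal F(d))$. When working at a point $P\in\PP^N$, we regard forms as elements of $\OO_{\PP^N,P}$ by dehomogenizing.

Let $X\subseteq \PP^N$ be a closed subscheme of pure dimension $n\geq1$ and codimension $c=N-n\geq1$. We say that some forms \emph{define} $X$ if they generate its ideal sheaf $\II_X$. They need not generate its saturated ideal $I_X=\Gamma_*(\II_X)$. Thus $X$ is a quasi-complete intersection if it is defined by $c+1$ forms, and a complete intersection if it is defined by $c$ forms. In the second case the forms do generate $I_X$, and $S\rightarrow\Gamma_*(\OO_X)$ is surjective. We call $X$ \emph{subcanonical} if it is locally Cohen--Macaulay and $\omega_X\cong\OO_X(\ell)$ for some $\ell\in\ZZ$, and \emph{arithmetically Cohen--Macaulay} if $S/I_X$ is Cohen--Macaulay.

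We use the following description of Koszul homology \cite[Theorems 1.6.16 and 1.6.17]{bruns}.

\begin{theorem}\label{thm:koszul}
Let $f_1,\ldots,f_p\in\mm$ be forms of degrees $d_1,\ldots,d_p$ which generate an ideal $I$ of height $c$, and let $H_i$ be the homology of their Koszul complex. Then $H_i=0$ for $i>p-c$, and
$$H_{p-c}\cong\Ext^c_S(S/I,S)(-d_1-\ldots-d_p).$$
Up to a shift this module is also $\Hom_S(S/I,S/\mathfrak a)$, where $\mathfrak a\subseteq I$ is generated by any regular sequence of $c$ forms.
\end{theorem}

The next result is due to Kunz \cite{kunz}. In the form stated it also follows from \cite[Proposition 1.4.9]{gulliksen}, since the first Koszul homology of the $c+1$ generators is $\Ext^c_R(R/I,R)\cong R/I$.

\begin{theorem}\label{thm:kunz}
Let $R$ be a regular local ring and $I$ an ideal of height $c$ such that $R/I$ is Gorenstein. If $I$ can be generated by $c+1$ elements, then it can be generated by $c$ elements.
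\end{theorem}

In particular, a subcanonical quasi-complete intersection is a local complete intersection. Lastly we need a well-known Lefschetz theorem.

\begin{lemma}\label{lem:lefschetz}
Let $X\subseteq\PP^N$ be the zero set of $p\leq N$ forms of positive degree. Then $X$ is nonempty, and $H^i(\PP^N,\ZZ)\rightarrow H^i(X,\ZZ)$ is an isomorphism for $i<N-p$. Hence $X$ is connected if $p<N$. If $X$ is smooth and $p\leq N-3$, then $\Pic(X)$ is generated by $\OO_X(1)$.
\end{lemma}

\begin{proof}
Nonemptiness is the projective dimension theorem. The complement $U$ of $X$ is a union of $p$ affine open sets with affine intersections. By the Andreotti--Frankel theorem and the Mayer--Vietoris sequence, $H_k(U,\ZZ)=0$ for $k\geq N+p$. Therefore $H^i(\PP^N,X;\ZZ)\cong H_{2N-i}(U,\ZZ)=0$ for $i\leq N-p$, which gives the isomorphisms. If $X$ is smooth and $p\leq N-3$, then $H^1(X,\OO_X)=0$ by the Hodge decomposition. So $\Pic(X)$ embeds in $H^2(X,\ZZ)$, which is generated by the hyperplane class.
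\end{proof}

\section{Relations among forms without common zeros}

This section is devoted to the inequality on which both bounds rest.

\begin{lemma}\label{lem:key}
Let $f_1,\ldots,f_p,\sigma_1,\ldots,\sigma_p$ be forms in $N+1$ variables, none of them a nonzero constant, with $\deg f_i+\deg\sigma_i=a>0$ for all $i$. If $\sum f_i\sigma_i=0$ and the $2p$ forms have no common zero in $\PP^N$, then $4p\geq 3(N+1)$.
\end{lemma}

Put $d_i=\deg f_i$. If $d_i=0$, then $f_i=0$, and we may replace $\sigma_i$ by $\sigma_i^2$ and $d_i$ by $-a$ without affecting the hypotheses. The case $d_i=a$ is symmetric. So we assume from now on that
\begin{equation}\label{eq:nonzero}
d_i(a-d_i)\neq0\quad\text{for all } i.
\end{equation}
The $2p$ forms generate an $\mm$-primary ideal, so the number $j=2p-(N+1)$ is nonnegative. We must show that $2j\geq N+1$.

Let $W$ be the free $S$-module with basis $u_1,v_1,\ldots,u_p,v_p$. We give it the symmetric bilinear form for which $(u_i,v_i)=1$ and all other products of basis vectors vanish. The element
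$$g=\sum_{i=1}^p(f_iu_i+\sigma_iv_i)$$
satisfies $(g,g)=0$. Extend the form to $E=\Wedge W$ by declaring different exterior powers to be orthogonal and setting
$$(w_1\wedge\ldots\wedge w_k,\;w'_1\wedge\ldots\wedge w'_k)=\det\big((w_r,w'_s)\big).$$
For $w\in W$ let $\iota_w$ be the antiderivation of $E$ with $\iota_w(w')=(w,w')$ for $w'\in W$. It is the adjoint of left multiplication by $w$. Define
$$D:E\rightarrow E,\qquad D(y)=\iota_g(y)+g\wedge y.$$
We will use three properties of these operators.
\begin{enumerate}
\item[(a)] $D$ is self-adjoint, and $D^2=(g,g)=0$.
\item[(b)] The module $\ker D/\im D$ has finite length. Indeed $D\iota_w+\iota_wD=(w,g)$, so this module is annihilated by all the $f_i$ and $\sigma_i$.
\item[(c)] The complex $(\Wedge^\bullet W,\iota_g)$ is the Koszul complex of the $2p$ forms. By Theorem \ref{thm:koszul} it is exact at $\Wedge^kW$ for $k>j$.
\end{enumerate}

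Now let $V$ be the free $S$-module with basis $e_0,\ldots,e_N$, and let $x=\sum x_ke_k\in V$. Put
$$\lambda_i=1-\frac{2d_i}{a},\qquad B=\sum_{i=1}^p\lambda_i\,u_i\wedge v_i,\qquad \zeta=\exp(B)=\prod_{i=1}^p(1+\lambda_i\,u_i\wedge v_i)\in E.$$
The planes spanned by the pairs $u_i,v_i$ are mutually orthogonal, and $(u_i\wedge v_i,u_i\wedge v_i)=-1$. Hence by \eqref{eq:nonzero},
\begin{equation}\label{eq:norm}
(\zeta,\zeta)=\prod_{i=1}^p(1-\lambda_i^2)=\prod_{i=1}^p\frac{4d_i(a-d_i)}{a^2}\neq0.
\end{equation}
This is where the characteristic matters. We write $E_{\geq k}=\bigoplus_{l\geq k}\Wedge^lW$, and call an $S$-linear map $\psi:\Wedge V\rightarrow E$ \emph{admissible} if for all $y\in\Wedge V$ and all $k$,
\begin{equation}\label{eq:adm}
D\psi(y)=\psi(x\wedge y),\qquad \psi(\Wedge^kV)\subseteq E_{\geq k},\qquad \psi(1)\equiv\zeta\pmod{\mm E}.
\end{equation}

\begin{lemma}\label{lem:jac}
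There exists an admissible map.
\end{lemma}

\begin{proof}
Let $J:\Wedge V\rightarrow E$ be the homomorphism of $S$-algebras with
$$J(e_k)=\frac2a\,\frac{\partial g}{\partial x_k}\in W,$$
and put $\psi(y)=J(y)\wedge\zeta$. The last two conditions in \eqref{eq:adm} are clear.

Differentiating $(g,g)=0$ gives $(g,J(e_k))=0$, so $\iota_gJ(y)=0$ for all $y$. Since $\iota_g(u_i\wedge v_i)=\sigma_iv_i-f_iu_i$, Euler's formula gives
$$J(x)=\sum_{i=1}^p\big((1-\lambda_i)f_iu_i+(1+\lambda_i)\sigma_iv_i\big)=g+\iota_gB.$$
As $B$ has even degree, $\iota_g\zeta=(\iota_gB)\wedge\zeta$, and therefore $D\zeta=J(x)\wedge\zeta$. For $y\in\Wedge^kV$ we obtain
$$D\psi(y)=(-1)^kJ(y)\wedge D\zeta=J(x)\wedge J(y)\wedge\zeta=\psi(x\wedge y),$$
which is the first condition.
\end{proof}

\begin{lemma}\label{lem:trunc}
There exists an admissible map which vanishes on $\Wedge^kV$ for all $k>j$.
\end{lemma}

\begin{proof}
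We first show that
\begin{equation}\label{eq:exact}
E_{\geq k}\cap\ker D\subseteq D(E_{\geq k+1})\quad\text{for } k>j,
\end{equation}
by descending induction on $k$. There is nothing to prove for $k>2p$. Let $y\in E_{\geq k}\cap\ker D$ have component $y_k$ in $\Wedge^kW$. The component of $Dy$ in $\Wedge^{k-1}W$ is $\iota_gy_k$, which must therefore vanish. By (c), $y_k=\iota_gy'$ for some $y'\in\Wedge^{k+1}W$. Then $y-Dy'$ lies in $E_{\geq k+1}\cap\ker D$, and the induction hypothesis applies to it.

Now let $k>j$, and suppose that $\psi$ is admissible and vanishes in degrees greater than $k$. Then $\psi(\Wedge^kV)\subseteq E_{\geq k}\cap\ker D$. Since $\Wedge^kV$ is free, \eqref{eq:exact} provides a linear map $s:\Wedge^kV\rightarrow E_{\geq k+1}$ with $Ds=\psi$ on $\Wedge^kV$. Define
$$\psi'(y)=\begin{cases}0 & \text{for } y\in\Wedge^kV,\\ \psi(y)-s(x\wedge y) & \text{for } y\in\Wedge^{k-1}V,\end{cases}$$
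and $\psi'=\psi$ in all other degrees. The identity $D\psi'(y)=\psi'(x\wedge y)$ holds in degrees $k$ and $k-1$, where both sides are zero. It holds in degree $k-2$ because $x\wedge x=0$, and elsewhere nothing has changed. The correction $s(x\wedge y)$ lies in $\mm E_{\geq k+1}$ and $k\geq1$, so the other two conditions are preserved. Thus $\psi'$ is admissible and vanishes in degrees greater than $k-1$. Starting from Lemma \ref{lem:jac} and repeating this step gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $\psi$ be as in Lemma \ref{lem:trunc}, and consider the cochain complex
$$K:\quad \Wedge^0V\xrightarrow{x\wedge}\Wedge^1V\xrightarrow{x\wedge}\cdots\xrightarrow{x\wedge}\Wedge^jV$$
in degrees $0,\ldots,j$. Let $K^\vee$ be the complex with $\Hom_S(\Wedge^kV,S)$ in degree $-k$ for $0\leq k\leq j$, and with the transposed differentials. Let $C$ be the complex with $E$ in every degree and with differential $D$. Then $\psi$ is a map of complexes $K\rightarrow C$. By (a), the rule $e\mapsto(e,\psi(-))$ defines a map of complexes $\psi^\vee:C\rightarrow K^\vee$.

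In degree $0$ the composite $\psi^\vee\psi:K\rightarrow K^\vee$ is multiplication by $(\psi(1),\psi(1))$, which is not in $\mm$ by \eqref{eq:norm} and \eqref{eq:adm}. The differentials of $K$ and $K^\vee$ have entries in $\mm$, so $\psi^\vee\psi$ is not homotopic to zero. As $K$ is a bounded complex of free modules, $\psi^\vee\psi$ is nonzero in the derived category $\mathbf D(S)$.

On the other hand, $\psi$ takes values in the canonical truncation $\tau_{\leq j}C$, and the restriction of $\psi^\vee$ to this subcomplex factors through its quotient $C'=\tau_{\geq -j}\tau_{\leq j}C$. Hence $\Hom_{\mathbf D(S)}(C',K^\vee)\neq0$. The complex $C'$ is a successive extension of the objects $H[-i]$ with $-j\leq i\leq j$, where $H=\ker D/\im D$. The complex $K^\vee$ is a successive extension of copies of $S[k]$ with $0\leq k\leq j$. So for some such $i$ and $k$,
$$\Ext^{i+k}_S(H,S)=\Hom_{\mathbf D(S)}(H[-i],S[k])\neq0.$$
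By (b), $H$ has finite length, and this forces $i+k=N+1$. Therefore $2j\geq N+1$.
\end{proof}

\section{Quasi-complete intersections}

We now produce a relation to which Lemma \ref{lem:key} applies.

\begin{lemma}\label{lem:syz}
Let $X\subseteq\PP^N$ be a subcanonical subscheme of pure dimension $n\geq1$ and codimension $c$, defined by forms $f_1,\ldots,f_{c+1}$ of positive degrees $d_1,\ldots,d_{c+1}$. Then their first Koszul homology $H_1$ is isomorphic to $\Gamma_*(\OO_X)(-a)$ for some $a>0$. Moreover, there are forms $\sigma_i$ of degrees $a-d_i$ which satisfy $\sum f_i\sigma_i=0$ and have no common zero on $X$.
\end{lemma}

\begin{proof}
Let $I=(f_1,\ldots,f_{c+1})$. By Theorem \ref{thm:koszul}, $H_1$ is a shift of $\Hom_S(S/I,S/\mathfrak a)$, where $S/\mathfrak a$ has depth $n+1\geq2$. Hence $H_1$ has depth at least $2$, and so $H_1=\Gamma_*(\widetilde H_1)$. Write $\omega_X\cong\OO_X(\ell)$ and $d=\sum d_i$. By the same theorem,
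$$\widetilde H_1\cong\mathcal Ext^c(\OO_X,\OO_{\PP^N})(-d)\cong\omega_X(N+1-d)\cong\OO_X(-a),$$
where $a=d-N-1-\ell$. The section $1$ of $\OO_X$ thus corresponds to an element of $H_1$ of degree $a$ which generates $\widetilde H_1$ at every point. Let $\sigma=(\sigma_1,\ldots,\sigma_{c+1})$ be a cycle representing it.

Let $P\in X$. By Theorem \ref{thm:kunz} the $f_i$ are not a minimal set of generators of $\II_{X,P}$, so they satisfy a relation over $\OO_{\PP^N,P}$ in which some coefficient is a unit. This relation is the sum of a multiple of $\sigma$ and a Koszul boundary, and the coefficients of a boundary vanish at $P$. Therefore $\sigma_i(P)\neq0$ for some $i$. In particular $a\geq d_i>0$.
\end{proof}

\begin{theorem}\label{thm:qci}
Let $X\subseteq\PP^N$ be a quasi-complete intersection of pure dimension $n\geq1$. Suppose that $X$ is a smooth variety with $n\geq 4$, or more generally that $X$ is a subcanonical subscheme. If $N\leq 4n-2$, then $X$ is a complete intersection.
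\end{theorem}

\begin{proof}
If $X$ is smooth and $n\geq4$, then $c+1\leq N-3$, so $X$ is subcanonical by Lemma \ref{lem:lefschetz}. Suppose that $X$ is not a complete intersection, and take the relation $\sum f_i\sigma_i=0$ of Lemma \ref{lem:syz}. No $\sigma_i$ is a nonzero constant, since otherwise $f_i$ could be omitted from the equations of $X$. The $f_i$ and $\sigma_i$ have no common zero in $\PP^N$. Lemma \ref{lem:key} now gives
$$4(N-n+1)\geq3(N+1),$$
that is, $N\geq 4n-1$.
\end{proof}

\begin{example}
The Segre threefold $\PP^1\times\PP^2\subseteq\PP^5$ is defined by three quadrics and is not a complete intersection. So the assumption $n\geq4$ is needed for varieties that are not subcanonical.
\end{example}

\section{Self-linkage and set-theoretic complete intersections}

A subscheme $X\subseteq\PP^N$ is \emph{self-linked} if there is a complete intersection $Y\supseteq X$ of the same dimension with $\II_Y:\II_X=\II_X$. When $X$ is a smooth variety, a subscheme $Y$ supported on $X$ is a \emph{primitive structure} of multiplicity $\mu$ if at each $P\in X$ there is a regular system of parameters $y_1,\ldots,y_N$ of $\OO_{\PP^N,P}$ with
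\begin{equation}\label{eq:prim}
\II_{X,P}=(y_1,\ldots,y_c),\qquad \II_{Y,P}=(y_1,\ldots,y_{c-1},y_c^\mu).
\end{equation}

\begin{theorem}\label{thm:self}
Let $X\subseteq\PP^N$ have pure dimension $n\geq1$, and suppose that either
\begin{enumerate}
\item $X$ is a subcanonical self-linked subscheme, or
\item $X$ is a smooth variety, $n\geq 3$, and some primitive multiple structure on $X$ is a complete intersection.
\end{enumerate}
If $N\leq 4n$, then $X$ is a complete intersection.
\end{theorem}

In both cases $X$ will turn out to be a quasi-complete intersection whose relation has the special shape $z^\mu=\sum f_i\sigma_i$. We gain over Theorem \ref{thm:qci} by subtracting two copies of this relation in independent variables.

\begin{lemma}\label{lem:double}
Let $X\subseteq\PP^N$ be a local complete intersection of pure dimension $n\geq1$ and codimension $c$, contained in a complete intersection $Y$ defined by $f_1,\ldots,f_c$. Suppose that there are a form $z$ of positive degree and an integer $\mu\geq2$ with
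\begin{equation}\label{eq:colon}
\II_X=\II_Y+(z),\qquad \II_Y:(z)=\II_Y+(z^{\mu-1}).
\end{equation}
If $N\leq4n$, then $X$ is defined by $z$ and $c-1$ of the $f_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:colon}, $z^\mu$ vanishes on $Y$. So $X$ and $Y$ have the same support, and $z^\mu=\sum f_i\sigma_i$ for some forms $\sigma_i$ with $\deg f_i+\deg\sigma_i=\mu\deg z$.

We claim that the $\sigma_i$ have no common zero $P\in X$. Since $\II_{X,P}$ can be generated by $c$ elements, there is a relation $\alpha z+\sum\beta_if_i=0$ over $\OO_{\PP^N,P}$ in which some coefficient is a unit. By \eqref{eq:colon} we can write $\alpha=\gamma z^{\mu-1}+\sum\gamma_if_i$. Thus $\alpha(P)=0$, and the unit is one of the $\beta_i$. Substituting, we find
$$\sum_{i=1}^c(\beta_i+\gamma\sigma_i+\gamma_iz)f_i=0.$$
The $f_i$ form a regular sequence, so every coefficient here vanishes at $P$. Hence $\sigma_i(P)\neq0$ whenever $\beta_i(P)\neq0$, which proves the claim.

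If some $\sigma_i$ is a nonzero constant, then $f_i$ can be omitted from the equations $f_1,\ldots,f_c,z$ of $X$, and we are done. Suppose that none is. Let $f_i',\sigma_i',z'$ be the same forms written in a second set of $N+1$ variables. Then
$$\sum_{i=1}^cf_i\sigma_i-\sum_{i=1}^cf_i'\sigma_i'+(z'-z)\sum_{k=0}^{\mu-1}z^k(z')^{\mu-1-k}=0.$$
This is a sum of $2c+1$ products of degree $\mu\deg z$, and no factor is a nonzero constant. By the claim, the factors have no common zero in $\PP^{2N+1}$. Lemma \ref{lem:key} gives $4(2c+1)\geq6(N+1)$. Since $c=N-n$, this says $N\geq4n+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:self}]
Let $Y$ be the given complete intersection. We check the hypotheses of Lemma \ref{lem:double}.

In case (1) we use the argument of the Gherardelli linkage theorem \cite[Theorem 2.5]{franco}. By duality,
$$\II_X/\II_Y=(\II_Y:\II_X)/\II_Y\cong\mathcal Hom(\OO_X,\OO_Y)\cong\omega_X\otimes\omega_Y^{-1}\cong\OO_X(-b)$$
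for some $b\in\ZZ$. The generating section of $(\II_X/\II_Y)(b)\subseteq\OO_Y(b)$ lifts to a form $z$, because $S\rightarrow\Gamma_*(\OO_Y)$ is surjective. This form is nonzero and vanishes on $X$, so $b>0$. We have $\II_X=\II_Y+(z)$ and $\II_Y:(z)=\II_Y:\II_X=\II_X$, which is \eqref{eq:colon} with $\mu=2$. By Theorem \ref{thm:kunz}, $X$ is a local complete intersection.

In case (2) we may assume that $Y$ has multiplicity $\mu\geq2$. Put $\JJ=\II_X/\II_Y$. By \eqref{eq:prim}, $\JJ/\JJ^2$ is a line bundle on $X$. As $X$ is the zero set of $c\leq N-3$ forms, Lemma \ref{lem:lefschetz} shows that this line bundle is $\OO_X(-b)$ for some $b$. Then $\JJ^\mu=0$ and
$$\JJ^i/\JJ^{i+1}\cong\OO_X(-ib)\quad\text{for }0\leq i<\mu.$$
If $b\leq0$, then $\JJ^{\mu-1}$ has a nonzero global section, which is impossible since $H^0(\OO_Y)=\CC$. So $b>0$. The Kodaira vanishing theorem gives $H^1(\OO_X((1-i)b))=0$ for $i\geq2$, and hence $H^1(\JJ^2(b))=0$. The section $1$ of $(\JJ/\JJ^2)(b)\cong\OO_X$ therefore lifts to a section of $\JJ(b)$, and then to a form $z$ of degree $b$. In the notation of \eqref{eq:prim}, the image of $z$ in $\OO_{Y,P}$ is a unit times $y_c$, and \eqref{eq:colon} follows.
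\end{proof}

\begin{remark}\label{rem:three}
Let $Y$ be a complete intersection supported on a smooth variety $X$, with multiplicity $\mu=\deg(Y)/\deg(X)\leq3$. Then $Y$ is primitive. To see this, divide $\OO_{Y,P}$ by $n$ elements which restrict to a regular system of parameters on $X$. The quotient is a Gorenstein local ring of length $\mu\leq3$, so its embedding dimension is at most $1$. Thus near $P$ the scheme $Y$ lies on a smooth variety of dimension $n+1$. Having no embedded components, it is the divisor $\mu X$ there. In particular, a smooth variety is self-linked exactly when it supports a complete intersection of multiplicity two.
\end{remark}

\begin{example}
The cubic scroll in $\PP^4$ is the zero set of the two forms
$$x_0x_2-x_1^2,\qquad x_0x_4^2-2x_1x_3x_4+x_2x_3^2.$$
Indeed, for $(x_0,x_1,x_2)=(s^2,st,t^2)$ the second form becomes $(sx_4-tx_3)^2$. The multiplicity is $6/3=2$. So by Remark \ref{rem:three}, the assumption $n\geq3$ in part (2) cannot be weakened.
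\end{example}

\section{Sharpness of the bounds}

The examples are obtained by adding up copies of the identity $s^2t^2-(st)^2=0$.

\begin{theorem}\label{thm:ex}
The following varieties exist, and are not arithmetically Cohen--Macaulay:
\begin{enumerate}
\item for every $n\geq 2$, a smooth subcanonical $n$-fold in $\PP^{4n-1}$ which is a quasi-complete intersection of quadrics;
\item for every $n\geq 1$, a smooth subcanonical $n$-fold in $\PP^{4n+1}$ which is self-linked by quadrics.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r=2n$ in case (1) and $r=2n+1$ in case (2), and give $\PP^{2r-1}$ the coordinates $s_1,t_1,\ldots,s_r,t_r$. The $3r$ quadrics $s_k^2,s_kt_k,t_k^2$ are linearly independent and have no common zero. They define a morphism
$$\phi:\PP^{2r-1}\rightarrow Q\subseteq\PP^{3r-1}$$
to the smooth quadric $Q$ with equation $q=\sum_{k=1}^r(A_kC_k-B_k^2)$. Let $\Lambda\subseteq Q$ be a general linear subspace of maximal dimension, and put $X=\phi^{-1}(\Lambda)$. The group $\mathrm{SO}(q)$ acts transitively on $Q$. By Kleiman's transversality theorem \cite[III, Theorem 10.8]{hartshorne2}, $X$ is either empty or smooth of pure codimension $c=\dim(Q)-\dim(\Lambda)$.

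In case (1), choose linear coordinates in which $q=\sum_{i=1}^{3n}F_iG_i$ and $\Lambda$ is defined by the $F_i$. Then $c=3n-1$, and $X\subseteq\PP^{4n-1}$ is defined by the $c+1$ quadrics $f_i=\phi^*F_i$. Since $3n<4n-1$, Lemma \ref{lem:lefschetz} shows that $X$ is nonempty and connected. So it is a smooth variety of dimension $n$. With $\sigma_i=\phi^*G_i$ we have $\sum f_i\sigma_i=0$.

In case (2), choose coordinates in which $q=\sum_{i=1}^{3n+1}F_iG_i-Z^2$ and $\Lambda$ is defined by $Z$ and the $F_i$. Then $c=3n+1$. Writing $f_i,\sigma_i,z$ for the pullbacks of $F_i,G_i,Z$, we see that $X\subseteq\PP^{4n+1}$ is defined by $f_1,\ldots,f_c,z$, and that
$$z^2=\sum_{i=1}^cf_i\sigma_i.$$
The scheme $Y$ defined by the $f_i$ alone therefore has support $X$. Again Lemma \ref{lem:lefschetz} shows that $X$ is a smooth variety of dimension $n$, and so $Y$ is a complete intersection. At each $P\in X$ some $\sigma_i$ is nonzero, say $\sigma_c$. Then
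$$\II_{X,P}=(f_1,\ldots,f_{c-1},z),\qquad\II_{Y,P}=(f_1,\ldots,f_{c-1},z^2),$$
and $X$ is self-linked by $Y$.

In both cases $X$ is defined by $c+1$ linearly independent quadrics. They satisfy a relation of degree $4$ whose coefficients have no common zero on $X$. This gives an exact sequence of vector bundles
$$0\rightarrow\OO_X(-4)\rightarrow\OO_X(-2)^{c+1}\rightarrow\II_X/\II_X^2\rightarrow0.$$
By adjunction, $\omega_X\cong\OO_X(2n-4)$ in case (1), and $\omega_X\cong\OO_X(2n-2)$ in case (2).

It remains to show that $X$ is not arithmetically Cohen--Macaulay. If $n=1$, then $X$ is an elliptic curve of degree $2^4/2=8$ in $\PP^5$, so it is not even linearly normal. Let $n\geq2$, and suppose that $R=S/I_X$ is Cohen--Macaulay. Then $R=\Gamma_*(\OO_X)$, and $R$ is Gorenstein because $X$ is subcanonical. Let $I$ be the ideal generated by the $c+1$ quadrics, and let $\mathcal Z$ and $\mathcal B$ be the modules of $1$-cycles and $1$-boundaries of their Koszul complex. By Theorem \ref{thm:koszul}, the terms of this complex in degrees $2,\ldots,c+1$ form a free resolution of $\mathcal B$, so $\pd\mathcal B\leq c-1$. By Lemma \ref{lem:syz}, $\mathcal Z/\mathcal B$ is a shift of $R$, which has projective dimension $c$. Hence $\pd\mathcal Z\leq c$ and
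$$\pd S/I\leq c+2<c+n+1=\dim S.$$
The Auslander--Buchsbaum formula shows that $I$ is saturated, so $I=I_X$. Thus $I_X$ is a Gorenstein ideal of height $c$ with $c+1$ minimal generators, which contradicts Theorem \ref{thm:kunz}.
\end{proof}

\begin{remark}
The first member of family (1) is a surface in $\PP^7$ with trivial canonical bundle. Its six quadrics have the same shape as the equations found by Barth \cite{barth} for abelian surfaces with a polarization of type $(2,4)$. For $n\geq3$ the varieties in family (2) have degree $8^n$ and, by Lemma \ref{lem:lefschetz}, Picard group generated by $\OO_X(1)$.
\end{remark}

Our method depends on having a single relation whose coefficients have no common zero on $X$. For a variety defined by $c+e$ equations with $e\geq2$, the relations form a vector bundle of rank $e$ on $X$, and this bundle need not have a line subbundle. We therefore leave open the best fraction in Faltings' criterion over $\CC$, which by Theorem \ref{thm:ex} lies between $\frac12$ and $\frac34$ for large $N$. We also do not know whether the word ``primitive'' can be removed from Theorem \ref{thm:self}.

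\end{document}
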